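\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
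\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}

\title{Fully Dynamic Least-Squares Regression\\ in $d^{\,2-\Omega(1/\log\log d)}$ Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic data structure for fully dynamic least-squares regression (LSR) in $d$ dimensions with worst-case update time $d^{2-\Omega(1/\log\log d)}$. It supports adaptive insertions and deletions of dense rows and maintains a $1/\poly(d)$-approximate solution, provided the data have $O(\log d)$-bit entries and polynomially bounded condition number. This beats the $O(d^2)$ update of recursive least squares by a superpolylogarithmic factor.

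The main ingredient is an algorithm for exact online matrix-vector multiplication (OMv) \emph{over the integers}. After $O(n^{2+\delta})$ preprocessing, it answers every query in deterministic time $n^{2-\Omega(\delta/\log\log n)}$. The published algorithms we know of save only polylogarithmic factors over the integers, and a factor $2^{\Omega(\sqrt{\log n})}$ over the Boolean semiring. For $n\times d$ matrices with $n\ge d^{K\log\log d}$, where $K$ is a constant, our saving is a fixed power of $d$. The algorithm reads precomputed tables at addresses that depend linearly on the query. A convexity argument and the Frobenius map together remove all cross terms.
\end{abstract}

\section{Introduction}

In least-squares regression (LSR) one is given $\bA\in\R^{n\times d}$ and $\bb\in\R^n$, and seeks an $\eps$-approximate solution, that is, a vector $\bx$ with
\begin{align}\label{eq:lsr}
\|\bA\bx-\bb\|_2\le(1+\eps)\min_{\bx'\in\R^d}\|\bA\bx'-\bb\|_2 .
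\end{align}
In filtering, control and online learning the observations change over time, and the solution has to follow them.

\vspace{2mm}
{\bf\noindent Dynamic Least Squares \ \ }
In the \emph{fully dynamic} problem each update adds or removes one labeled row, and a solution of \eqref{eq:lsr} must be reported after every update. Recursive least squares \cite{Pla50,Kal60} does this with $O(d^2)$ operations, by applying a rank-one correction to $(\bA^\top\bA)^{-1}$.

Jiang, Peng and Weinstein \cite{JPW23} studied when this can be improved. For insertions only and constant $\eps$, they obtained amortized time $\wt O(d)$ on long update sequences. They also proved that $d^{2-o(1)}$ time is necessary once deletions or high accuracy are required, assuming the Online Matrix-Vector (OMv) conjecture \cite{HKNS15}. This leaves open whether the classical update is optimal up to logarithmic factors. Our first result shows that it is not, even with deletions and high accuracy together.

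\begin{theorem}[Faster fully dynamic LSR, informal]\label{thm:lsr-inf}
Suppose the data have $\poly(d)$ rows, $O(\log d)$-bit entries and least singular value at least $1/\poly(d)$. There is a deterministic data structure that maintains a $1/\poly(d)$-approximate LSR solution under row insertions and deletions, with worst-case update time
\[
d^{\,2-\Omega(1/\log\log d)}.
\]
\end{theorem}

Since the data structure is deterministic, it is correct against an adaptive adversary.

Any such data structure must speed up online matrix-vector multiplication over the integers (Remark~\ref{rem:converse}). In that problem an $n\times n$ matrix $\bM$ is preprocessed, and each product $\bM\bv$ must be returned before the next vector arrives. Over the Boolean semiring, Larsen and Williams \cite{LW17} achieve randomized amortized time $n^2/2^{\Omega(\sqrt{\log n})}$. Their algorithm relies on the fact that one nonzero term decides a Boolean sum, which has no counterpart for integer sums. Over the integers, and even over $\F_2$, the published algorithms we know of for general matrices save only polylogarithmic factors \cite{ADKF70,Wil07,LZ09}. Our main technical result is the following.

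\begin{theorem}[Faster OMv over the integers, informal]\label{thm:omv-inf}
For every fixed $\delta\in(0,1]$, an $n\times n$ matrix of $O(\log n)$-bit integers can be preprocessed in $O(n^{2+\delta})$ time so that its exact product with any vector of $O(\log n)$-bit integers takes $n^{2-\Omega(\delta/\log\log n)}$ time. Both bounds are deterministic and worst-case.
\end{theorem}

Regression matrices are often very tall. If the number of rows is slightly superpolynomial in $d$, the same method computes all the predictions $\bA\bx$ in time polynomially smaller than $d$ per row.

\begin{theorem}[Polynomial saving for tall matrices, informal]\label{thm:tall-inf}
There are constants $\gamma,K>0$ such that, for $n\ge d^{K\log\log d}$, an $n\times d$ matrix of $O(\log d)$-bit integers can be preprocessed in $O(n^{1.01})$ time so that each product with a vector of $O(\log d)$-bit integers takes $O(nd^{1-\gamma})$ time.
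\end{theorem}

These results have two limitations. The bounds in Theorems~\ref{thm:lsr-inf} and~\ref{thm:omv-inf} have exponent $2-o(1)$, so they fall short of refuting the OMv conjecture and are consistent with the lower bounds of \cite{JPW23}. Also, our constants are enormous, and we make no claim of practicality.

\subsection{Related work}

\paragraph{Dynamic regression.}
The insertion-only algorithm of \cite{JPW23} samples rows by their online leverage scores. Goranci, Kyng, Probst Gutenberg, Zhao and Z\"ocklein \cite{GKPZZ26} recently proved that a near-linear number of samples suffices against an adaptive adversary. That line of work concerns low accuracy and insertions only, whereas we treat the cases that \cite{JPW23} prove to be OMv-hard.

\paragraph{Online matrix-vector multiplication.}
Williams \cite{Wil07} obtains query time $O(n^2/\log^2n)$ over any fixed finite semiring. Truly subquadratic bounds are known for Boolean OMv in the cell-probe model \cite{LW17,CKL18}, and on the RAM for matrices of bounded VC-dimension \cite{ABM25}. For generic matrices, algebraic algorithms need $\Omega(n^2)$ multiplications even with preprocessing \cite{Win70}. Our algorithm lies outside that model, since it uses table lookups and identities that hold only in finite fields.

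\paragraph{Origins of the techniques.}
We lay out a block of the matrix in an abelian group, as in the group-theoretic approach to matrix multiplication \cite{CKSU05}. Sch\"onhage \cite{Sch81} showed how to fit a small extra computation into a larger one at almost no cost, and Coppersmith \cite{Cop82} used the positions of such extra parts in a tensor power. Sections~\ref{sec:gadget} and~\ref{sec:amp} adapt these two ideas. The same identity of Sch\"onhage underlies the recent algorithms of Alman and Vassilevska Williams \cite{AV26} for 3SUM, APSP and hinted OMv, which do not cover OMv without hints. Our use of convexity goes back to Behrend \cite{Beh46}. Evaluating a polynomial by lookups in tables over small fields is an idea we take from Kedlaya and Umans \cite{KU11}.

\section{Technical Overview}

This section is informal. The proofs are in Sections~\ref{sec:omv} and~\ref{sec:lsr}.

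\subsection{Algorithm for integer OMv}

By the Chinese remainder theorem it suffices to work modulo a small prime $p$. A table of polynomial size has addresses of $O(\log n)$ bits. In the Four Russians method \cite{ADKF70} an address is a short piece of $\bv$, so a lookup accounts for only $O(\log n)$ coordinates of $\bv$. Our addresses consist of a few linear combinations of \emph{many} coordinates. The tables apply polynomials to these addresses, and the difficulty is to cancel the cross terms that this creates.

\paragraph{Breaking even.}
Let $q$ be a power of $p$. For $v_0,v_1\in\F_p$ we have $(v_0+v_1\theta)^q=v_0+v_1\theta^q$. If row $s\in\{0,\dots,q-1\}$ is represented by $\theta^s$, then the $2q$ row--column pairs of a $q\times2$ matrix land on $2q$ distinct exponents. So evaluation at $2q$ points $\theta$ computes the product, at one lookup per matrix entry.

\paragraph{Using some exponents many times.}
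We next take exponents in a two-dimensional torus. Columns are represented by points of a parabola, whose two endpoints are the two ordinary columns above. We remove a few rows, so that no remaining row can reach a certain small square, which we call the \emph{hole}. This loses only about four times the area of the hole. Each of the many interior points of the parabola then gets its own set of rows, which it maps onto the hole. The total number of row--column pairs now exceeds the number of exponents.

\paragraph{Separating the pairs.}
In a product of many such tori, the columns fall into classes according to which interior points they use and where. We keep only classes that form an error-correcting code. By strict convexity, a product of $q$ columns can affect an output only if almost all of them lie in one class. We then construct polynomials in few variables that recognize a class and ignore a small fraction of factors from other classes. What remains is the $q$-th power of a sum over a single class, which has no cross terms in characteristic $p$.

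\paragraph{The cost.}
With $O(k)$ tori we save a factor $2^k$, using tables of size $q^{O(k)}$. We need $q\ge p$ and $q\ge2k$, so $q$ is polylogarithmic and $k=\Theta(\log n/\log\log n)$. The blocks have $q^{O(k)}$ rows but only $2^{O(k)}$ columns, which explains the larger saving for tall matrices.

\subsection{Algorithm for fully dynamic LSR}

About every $\sqrt d$ updates we invert the Gram matrix approximately and preprocess the inverse. The updates since the last inversion form a correction of rank $O(\sqrt d)$, which the Woodbury identity handles. Each update then needs $O(1)$ products with a preprocessed matrix and $\wt O(d^{1.9})$ further work.

\section{Preliminary}

\paragraph{Notations.}
We write $[n]=\{1,\dots,n\}$, and logarithms are in base $2$. The notation $\wt O$ hides $\poly\log d$ factors, $\|\cdot\|$ is the spectral norm, and $\dist$ is the Hamming distance. For vectors $\theta$ and $y$ of equal length, $\theta^y=\prod_i\theta_i^{y_i}$. We identify $\Z_L$ with $\{0,\dots,L-1\}$ when writing inequalities.

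\subsection{Model}

We use the word RAM, with words of length logarithmic in the input size. A \emph{$B$-bit number} is an integer multiple of $2^{-B}$ of absolute value at most $2^B$.

\begin{definition}[Bounded fully dynamic LSR]\label{def:lsr}
Fix a constant $C\ge2$. The data structure receives $(\bA^{(0)},\bb^{(0)})$, where $\bA^{(0)}$ has $d$ columns. Update $t$ specifies a labeled row $(\ba,\beta)$ to be inserted or deleted, producing $(\bA^{(t)},\bb^{(t)})$. The instance is \emph{$C$-bounded} if every matrix $[\bA^{(t)},\bb^{(t)}]$ has at most $d^C$ rows, has $\lceil C\log d\rceil$-bit entries, and has all $d+1$ singular values at least $d^{-C}$. After each update the data structure must output a solution of \eqref{eq:lsr} with $\eps=d^{-C}$.
\end{definition}

A bound of this kind on the singular values is also used for the algorithm of \cite{JPW23}.

\subsection{Mathematical tools}

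\begin{fact}[Finite fields]\label{fact:field}
Let $q$ be a power of a prime $p$, let $\F=\F_{q^2}$, and let $L=q^2-1$.
\begin{enumerate}
\item $(x+y)^q=x^q+y^q$ in every commutative $\F_p$-algebra, and $v^q=v$ for $v\in\F_p$.
\item For even $D$ and $y\in\Z_L^D$, the sum $\sum_{\theta\in(\F^*)^D}\theta^y$ equals $L^D=1$ in $\F$ if $y=0$, and equals $0$ otherwise.
\end{enumerate}
\end{fact}

\begin{fact}[Woodbury identity]\label{fact:woodbury}
Let $\bH$ be invertible and let $\bD$ be diagonal with diagonal entries $\pm1$. If $\wt\bG=\bH^{-1}+\bW\bD\bW^\top$ is invertible, then so is $\bK=\bD+\bW^\top\bH\bW$, and
\[
\bK^{-1}=\bD-\bD\bW^\top\wt\bG^{-1}\bW\bD,\qquad
\wt\bG^{-1}=\bH-\bH\bW\bK^{-1}\bW^\top\bH .
\]
\end{fact}

\begin{fact}[Perturbation of the inverse]\label{fact:perturb}
If $\|\bN^{-1}\|\,\|\bE\|\le1/2$, then $\bN+\bE$ is invertible, $\|(\bN+\bE)^{-1}\|\le2\|\bN^{-1}\|$, and $\|(\bN+\bE)^{-1}-\bN^{-1}\|\le2\|\bN^{-1}\|^2\|\bE\|$.
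\end{fact}

For $n\le d$, two $n\times n$ matrices of $O(\log d)$-bit numbers can be multiplied exactly in $\wt O(n^{2.4})$ time \cite{CW90}. The following standard consequence is proved in Appendix~\ref{app:newton}.

\begin{fact}[Approximate inversion]\label{fact:newton}
Let $\bN$ be an $n\times n$ matrix of $O(\log d)$-bit numbers, with $n\le d$ and known bounds $\|\bN\|,\|\bN^{-1}\|\le d^{O(1)}$. For any $\xi=d^{-O(1)}$, a matrix $\bX$ of $O(\log d)$-bit numbers with $\|\bX-\bN^{-1}\|\le\xi$ can be computed deterministically in $\wt O(n^{2.4})$ time.
\end{fact}

\section{Online matrix-vector multiplication over the integers}\label{sec:omv}

\begin{theorem}[Formal version of Theorems~\ref{thm:omv-inf} and~\ref{thm:tall-inf}]\label{thm:omv}
There is an absolute constant $\gamma>0$ such that the following holds for all fixed $C\ge1$ and $\delta\in(0,1]$. Let $\bM\in\Z^{n\times d}$, and suppose that $\bM$ and all queries $\bv\in\Z^d$ have entries of absolute value at most $d^C$. There are deterministic data structures that return $\bM\bv$ exactly, with the following worst-case bounds.
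\begin{enumerate}
\item If $n=d$, preprocessing takes $O(n^{2+\delta})$ time and a query takes $O(n^{2-\gamma\delta/\log\log n})$ time.
\item If $n\ge d^{(4/\delta)\log\log d}$, preprocessing takes $O(n^{1+\delta})$ time and a query takes $O(nd^{1-\gamma})$ time.
\end{enumerate}
\end{theorem}

Section~\ref{sec:gadget} builds a gadget in a two-dimensional torus, and Section~\ref{sec:amp} amplifies it. Section~\ref{sec:selector} constructs the polynomials stored in the tables. Sections~\ref{sec:ds} and~\ref{sec:time} give the data structure and its running time.

\vspace{2mm}
{\bf\noindent Parameters \ \ }
We use the absolute constants
\[
\lambda=2^{13},\qquad h=2^{100},\qquad\rho=2^{-7}.
\]
Fix a prime $p$, an integer $k\ge1$, and a power $q$ of $p$ with
\begin{align}\label{eq:q}
q\ge\max\{2^{128},\,2k\}.
\end{align}
Define
\[
\F=\F_{q^2},\qquad L=q^2-1,\qquad
\sigma=\Big\lfloor\frac{L}{2q\lambda^2}\Big\rfloor,\qquad
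R=\sigma q\lambda^2,\qquad
w=\Big\lfloor\frac{L}{\sqrt h}\Big\rfloor .
\]
Since $q\ge4h\lambda^2$, we have $2q\lambda^2\le L/h$. Therefore
\begin{align}\label{eq:params}
(1-1/h)L\le2R\le L
\qquad\text{and}\qquad
\frac{L^2}{2h}\le w^2\le\frac{L^2}{h}.
\end{align}

\subsection{A planar gadget}\label{sec:gadget}

A \emph{symbol} is an integer $a\in\{0,1,\dots,\lambda\}$. The symbols $0$ and $\lambda$ are \emph{ordinary}, and the others are \emph{special}. The \emph{exponent} of $a$ is
\[
e(a)=\big(e_1(a),e_2(a)\big)=\sigma\cdot\big(\lambda a,\ a(\lambda-a)\big)\in\Z^2 .
\]
Note that $0\le e_2(a)\le e_1(a)\le R/q$, that $q\,e(0)=(0,0)$, and that $q\,e(\lambda)=(R,0)$.

In the group $\Z_L^2$ define the \emph{hole} $Y=\{0,\dots,w-1\}^2$ and the row sets
\begin{align*}
S_{\ord}&=\{s:0\le s_1<R\}\setminus\{s:0\le s_1<w,\ s_2\in\{-w+1,\dots,w-1\}\bmod L\},\\
S_a&=Y-q\,e(a)\qquad\text{for each special symbol }a.
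\end{align*}

\begin{lemma}[Gadget]\label{lem:gadget}
Let $a_1,\dots,a_q$ be any symbols and let $z=\sum_{\nu=1}^qe(a_\nu)$. The following hold in $\Z_L^2$.
\begin{enumerate}
\item The map $(s,a)\mapsto s+q\,e(a)$ is injective on $S_\ord\times\{0,\lambda\}$, and $2|S_\ord|\ge(1-5/h)L^2$.
\item If $s\in S_\ord$, then $s+z\notin Y$.
\item If $a$ is special, $s\in S_a$ and $s+z\in Y$, then $a_\nu\ne a$ for at most $\rho^3q$ indices $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
As integers, the coordinates of $z$ satisfy $0\le z_2\le z_1\le R$.

{\bf Part 1.} Since $2R\le L$, the first coordinate of $s+q\,e(a)$ lies in $[0,R)$ for $a=0$ and in $[R,2R)$ for $a=\lambda$. So the image determines $a$, and then $s$. By Eq.~\eqref{eq:params},
\[
2|S_\ord|\ge2RL-4w^2\ge(1-5/h)L^2 .
\]

{\bf Part 2.} Suppose $0\le s_1<R$ and $s+z\in Y$. The integer $s_1+z_1$ lies in $[0,L)$, so $s_1+z_1<w$. Hence $s_1<w$ and $0\le z_2\le z_1<w$. Since $s_2+z_2\in\{0,\dots,w-1\}$ modulo $L$, we get $s_2\in\{-w+1,\dots,w-1\}$ modulo $L$. Thus $s$ is one of the points removed from $S_\ord$.

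{\bf Part 3.} Let $\Delta=z-q\,e(a)\in\Z^2$. Both $s+z$ and $s+q\,e(a)$ lie in $Y$, so each coordinate of $\Delta$ is congruent modulo $L$ to an integer in $(-w,w)$. Each coordinate also has absolute value at most $R$, and $R+w\le L$. Hence $|\Delta_1|,|\Delta_2|<w$.

For every symbol $a'$, expanding the definition of $e$ gives
\[
\sigma(a'-a)^2=\Big(1-\frac{2a}{\lambda}\Big)\big(e_1(a')-e_1(a)\big)-\big(e_2(a')-e_2(a)\big).
\]
Summing over $a'=a_1,\dots,a_q$, we obtain
\[
|\{\nu:a_\nu\ne a\}|
\le\sum_{\nu=1}^q(a_\nu-a)^2
\le\frac{|\Delta_1|+|\Delta_2|}{\sigma}
\le\frac{2wq\lambda^2}{R}
\le\frac{6\lambda^2}{\sqrt h}\,q
\le\rho^3q .
\]
The second step uses $|1-2a/\lambda|\le1$. The fourth uses $w\le L/\sqrt h$ and $R\ge L/3$. The last uses $6\cdot2^{26-50}\le2^{-21}$.
\end{proof}

\subsection{Amplification}\label{sec:amp}

We take $k$ segments, each made of $h$ copies of the gadget, and use a special symbol in exactly one copy of each segment. A \emph{letter} records the position and the symbol, so the alphabet is
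\[
\cA=[h]\times[\lambda-1],\qquad 2^{12}h\le|\cA|\le2^{113}.
\]
For a letter $\alpha=(i,a)$ let
\[
S_\alpha=S_\ord^{\,i-1}\times S_a\times S_\ord^{\,h-i},\qquad
J_\alpha=\{0,\lambda\}^{i-1}\times\{a\}\times\{0,\lambda\}^{h-i}.
\]
For a word $c\in\cA^k$ let $S_c=\prod_{g\in[k]}S_{c_g}$ and $J_c=\prod_{g\in[k]}J_{c_g}$. Then $S_c$ is a subset of the group
\[
\Gamma=(\Z_L^2)^{hk},\qquad N:=|\Gamma|=L^{2hk}.
\]
An element $j\in J_c$ is a string of $hk$ symbols, and $e(j)\in\Gamma$ is defined symbol by symbol. The sets $J_c$ are pairwise disjoint, because the special symbols of $j$ determine $c$. All the sets $S_c$ have the same size, which we call $r$.

Let $\cC\subseteq\cA^k$ be a maximal set of words with pairwise distance at least $\rho k$, chosen greedily. We call its elements \emph{classes}, and we put $J=\bigcup_{c\in\cC}J_c$. The data structure will handle an $r\times|J|$ block with $N$ lookups, so the next lemma measures the saving.

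\begin{lemma}[Size of a block]\label{lem:size}
We have $r\,|J|\ge2^kN$.
\end{lemma}

\begin{proof}
At most $2^k|\cA|^{\rho k}\le4^k$ words lie at distance less than $\rho k$ from a given word. By maximality,
\[
|\cC|\ge(|\cA|/4)^k\ge(2^{10}h)^k .
\]
For every letter $\alpha$,
\[
|S_\alpha|\,|J_\alpha|=w^2\,(2|S_\ord|)^{h-1}
\ge\frac{L^{2h}}{2h}\,(1-5/h)^{h}
\ge\frac{L^{2h}}{2^9h}.
\]
Here the second step uses Eq.~\eqref{eq:params} and Lemma~\ref{lem:gadget}(1), and the third uses $(1-5/h)^h\ge2^{-8}$ for $h\ge100$. Therefore
\[
r\,|J|=\sum_{c\in\cC}|S_c|\,|J_c|\ge(2^{10}h)^k\Big(\frac{L^{2h}}{2^9h}\Big)^k=2^kN. \qedhere
\]
\end{proof}

\begin{lemma}[One class dominates]\label{lem:dominate}
Let $c\in\cC$, $s\in S_c$ and $j\in J_c$.
\begin{enumerate}
\item If $s'\in S_c$ and $j'\in J_c$ satisfy $s'+q\,e(j')=s+q\,e(j)$, then $(s',j')=(s,j)$.
\item Let $c',c^{(1)},\dots,c^{(q)}\in\cC$, $s'\in S_{c'}$ and $j^{(\nu)}\in J_{c^{(\nu)}}$ satisfy
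\begin{align}\label{eq:collision}
s'+\sum_{\nu=1}^qe(j^{(\nu)})=s+q\,e(j).
\end{align}
Then $c^{(\nu)}\ne c'$ for at most $\rho^2q$ indices $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, consider each copy of the gadget separately. In a copy where $c$ uses ordinary symbols, apply Lemma~\ref{lem:gadget}(1). In the other copies $j$ and $j'$ have the same symbol, so $s$ and $s'$ agree there too.

For the second claim, fix a segment $g\in[k]$ and write $c_g=(i,a)$. Consider Eq.~\eqref{eq:collision} in copy $i$ of this segment. The right-hand side lies in $S_a+q\,e(a)=Y$. By Lemma~\ref{lem:gadget}(2), the component of $s'$ in this copy is not in $S_\ord$. Hence $c'_g=(i,a')$ for some special symbol $a'$, and the component lies in $S_{a'}$.

By Lemma~\ref{lem:gadget}(3), all but at most $\rho^3q$ of the strings $j^{(\nu)}$ have the symbol $a'$ in this copy. Each such string has $c^{(\nu)}_g=(i,a')=c'_g$. Summing over the segments gives
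\[
\sum_{\nu=1}^q\dist(c^{(\nu)},c')\le\rho^3qk .
\]
Every $\nu$ with $c^{(\nu)}\ne c'$ contributes at least $\rho k$ to this sum, so there are at most $\rho^2q$ of them.
\end{proof}

\subsection{Selector polynomials}\label{sec:selector}

For $c\in\cC$, let $\bu_c\in\{0,1\}^{[k]\times\cA}$ be the vector whose entry $(g,\alpha)$ is $1$ exactly when $c_g=\alpha$. The vectors $(1,\bu_c)$ have length $m:=1+k|\cA|=O(k)$.

\begin{lemma}[Selectors]\label{lem:selector}
For each $c\in\cC$ there is a homogeneous polynomial $Q_c$ of degree $q$ in $m$ variables over $\F_p$ with the following property. Take one indeterminate $x_{c''}$ for each $c''\in\cC$, and expand
\[
Q_c\Big(\sum_{c''\in\cC}x_{c''}\cdot(1,\bu_{c''})\Big)=\sum_{|\mu|=q}\tau_{c,\mu}\,x^\mu .
\]
Then for every $c'\in\cC$,
\begin{align}\label{eq:selector}
\sum_{\mu:\ \mu_{c'}\ge(1-\rho^2)q}\tau_{c,\mu}\,x^\mu=\mathbf 1_{c=c'}\cdot x_c^q .
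\end{align}
All the $Q_c$ can be computed in $q^{O(k)}$ time.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\rho^2q\rfloor+1$, so that $\rho^2q<\ell\le2\rho^2q$. Let $X=(X_{g,\alpha})$ be a vector of $m-1$ variables, and let $\mathfrak m_c\subset\F_p[X]$ be the ideal generated by the entries of $X-\bu_c$.

\vspace{2mm}
{\bf Step 1.} We construct a polynomial $f_c$ of degree at most $q$ with
\begin{align}\label{eq:flat}
f_c\equiv\mathbf 1_{c=c'}\pmod{\mathfrak m_{c'}^{\ell}}\qquad\text{for all }c'\in\cC .
\end{align}
Let
\[
P_c=\Big(\prod_{g\in[k]}X_{g,c_g}\Big)^{\lceil\ell/(\rho k)\rceil}.
\]
If $c'\ne c$, then at least $\rho k$ of the variables $X_{g,c_g}$ lie in $\mathfrak m_{c'}$, so $P_c\in\mathfrak m_{c'}^\ell$.

Since $P_c(\bu_c)=1$, the polynomial $\sum_{i<\ell}(1-P_c)^i$ is an inverse of $P_c$ modulo $\mathfrak m_c^\ell$. Expand it in powers of $X-\bu_c$ and drop the terms of degree at least $\ell$. The result $\bar P_c$ is still an inverse modulo $\mathfrak m_c^\ell$. Then $f_c=P_c\bar P_c$ satisfies Eq.~\eqref{eq:flat}, and by Eq.~\eqref{eq:q},
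\[
\deg f_c\le\ell/\rho+k+\ell\le2\rho q+q/2+2\rho^2q\le q .
\]

\vspace{2mm}
{\bf Step 2.} Define $Q_c(X_0,X)=X_0^q\,f_c(X/X_0)$, and fix $c'\in\cC$. Expanding $f_c$ around $\bu_{c'}$ and using Eq.~\eqref{eq:flat}, we have
\begin{align}\label{eq:homog}
Q_c(X_0,X)=\mathbf 1_{c=c'}\cdot X_0^q+\sum_{\ell\le|\pi|\le q}\eta_\pi\,X_0^{\,q-|\pi|}\,(X-X_0\bu_{c'})^\pi
\end{align}
for some coefficients $\eta_\pi\in\F_p$, where $\pi$ ranges over multi-indices.

Now substitute $X_0=\sum_{c''}x_{c''}$ and $X=\sum_{c''}x_{c''}\bu_{c''}$. The vector
\[
X-X_0\bu_{c'}=\sum_{c''}x_{c''}(\bu_{c''}-\bu_{c'})
\]
does not involve $x_{c'}$. So the sum over $\pi$ in Eq.~\eqref{eq:homog} has degree at most $q-\ell<(1-\rho^2)q$ in $x_{c'}$, and it contributes nothing to Eq.~\eqref{eq:selector}. By Fact~\ref{fact:field}(1), $X_0^q=\sum_{c''}x_{c''}^q$, and the only monomial here that contains $x_{c'}$ is $x_{c'}^q$. This proves Eq.~\eqref{eq:selector}.

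The construction of $Q_c$ uses polynomials in $O(k)$ variables of degree at most $q^2$, and $|\cC|=2^{O(k)}$. It therefore takes $q^{O(k)}$ time. The coefficients $\tau_{c,\mu}$ are used only in the analysis and are never computed.
\end{proof}

\subsection{Data structure}\label{sec:ds}

We first treat one block $\bM\in\F_p^{[r]\times J}$ and one vector $\bv\in\F_p^J$. For each class $c$ fix a bijection $s_c:[r]\to S_c$. The evaluation points form the set $\Theta=(\F^*)^{2hk}$, which has size $N$.

The \emph{address} of $\bv$ at $\theta\in\Theta$ is
\begin{align}\label{eq:address}
\phi_\bv(\theta)=\sum_{c\in\cC}V_c(\theta)\cdot(1,\bu_c)\in\F^m,
\qquad\text{where}\quad V_c(\theta)=\sum_{j\in J_c}v_j\,\theta^{e(j)} .
\end{align}
The \emph{table} of $\bM$ stores, for every $\theta\in\Theta$ and $\zeta\in\F^m$, the field element
\begin{align}\label{eq:table}
\Tab_\bM[\theta,\zeta]=\sum_{c\in\cC}Q_c(\zeta)\sum_{i\in[r]}\sum_{j\in J_c}\bM_{i,j}\,\theta^{-s_c(i)-q\,e(j)} .
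\end{align}
The addresses do not depend on $\bM$, and the table does not depend on $\bv$.

\begin{lemma}[Lookup identity]\label{lem:identity}
For every $i'\in[r]$,
\[
(\bM\bv)_{i'}=\sum_{c'\in\cC}\ \sum_{\theta\in\Theta}\theta^{s_{c'}(i')}\cdot\Tab_\bM[\theta,\phi_\bv(\theta)] .
\]
\end{lemma}

\begin{proof}
Fix $c,c'\in\cC$, $i\in[r]$ and $j\in J_c$, and put $y=s_{c'}(i')-s_c(i)-q\,e(j)\in\Gamma$. By Eq.~\eqref{eq:table}, it suffices to prove
\begin{align}\label{eq:goal}
\sum_{\theta\in\Theta}\theta^y\,Q_c(\phi_\bv(\theta))=\mathbf 1_{c=c'}\cdot\mathbf 1_{i=i'}\cdot v_j .
\end{align}
With $V=(V_{c''})_{c''\in\cC}$, we have $Q_c(\phi_\bv(\theta))=\sum_\mu\tau_{c,\mu}V(\theta)^\mu$.

Fix $\mu$, and let $c^{(1)},\dots,c^{(q)}$ list each class $c''$ exactly $\mu_{c''}$ times. Then $V(\theta)^\mu$ is a linear combination of monomials $\theta^{e(j^{(1)})+\dots+e(j^{(q)})}$ with $j^{(\nu)}\in J_{c^{(\nu)}}$. By Fact~\ref{fact:field}(2), such a monomial contributes to $\sum_\theta\theta^yV(\theta)^\mu$ only if Eq.~\eqref{eq:collision} holds with $s=s_c(i)$ and $s'=s_{c'}(i')$. Lemma~\ref{lem:dominate}(2) therefore gives
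\begin{align}\label{eq:vanish}
\sum_{\theta\in\Theta}\theta^y\,V(\theta)^\mu=0\qquad\text{whenever }\mu_{c'}<(1-\rho^2)q .
\end{align}
Consequently,
\begin{align*}
\sum_{\theta}\theta^y\,Q_c(\phi_\bv(\theta))
&=\sum_{\theta}\theta^y\sum_{\mu:\ \mu_{c'}\ge(1-\rho^2)q}\tau_{c,\mu}V(\theta)^\mu\\
&=\mathbf 1_{c=c'}\sum_{\theta}\theta^y\,V_c(\theta)^q\\
&=\mathbf 1_{c=c'}\sum_{j'\in J_c}v_{j'}\sum_\theta\theta^{\,y+q\,e(j')}\\
&=\mathbf 1_{c=c'}\cdot\mathbf 1_{i=i'}\cdot v_j .
\end{align*}
The first step is Eq.~\eqref{eq:vanish}, the second is Eq.~\eqref{eq:selector}, and the third is Fact~\ref{fact:field}(1). For the last step, let $c=c'$. By Lemma~\ref{lem:dominate}(1), $y+q\,e(j')=0$ holds exactly when $i=i'$ and $j=j'$, and Fact~\ref{fact:field}(2) applies. This proves Eq.~\eqref{eq:goal}.
\end{proof}

For a general matrix, pad with zeros and cut it into $r\times|J|$ blocks $\bM_{I,K}$. Cut $\bv$ into matching pieces $\bv_K$. Preprocessing builds the table of every block, and Algorithm~\ref{alg:query} answers a query. The formula in Lemma~\ref{lem:identity} is linear in the table entries, with coefficients that are the same for every block. So we may add the entries over $K$ before applying the formula, and the algorithm returns $\bM\bv$.

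\begin{algorithm}[!htbp]
\caption{\textsc{Query}($\bv$) over $\F_p$}\label{alg:query}
\begin{algorithmic}[1]
\State Compute $\phi_{\bv_K}(\theta)$ for every column block $K$ and every $\theta\in\Theta$ \label{line:address}
\For{each row block $I$}
\State $z(\theta)\gets\sum_K\Tab_{\bM_{I,K}}[\theta,\phi_{\bv_K}(\theta)]$ for every $\theta\in\Theta$ \label{line:lookup}
\State $\widehat z(y)\gets\sum_{\theta\in\Theta}\theta^y z(\theta)$ for every $y\in\Gamma$ \label{line:dft}
\State Output $\sum_{c\in\cC}\widehat z(s_c(i))$ as entry $i$ of block $I$, for every $i\in[r]$ \label{line:out}
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Runtime analysis}\label{sec:time}

\begin{lemma}[Running time over $\F_p$]\label{lem:time}
There is an absolute constant $C_0\ge1$ with the following property. If $n\ge q^{C_0k}$ and $d\ge2^{C_0k}$, then a matrix in $\F_p^{n\times d}$ can be preprocessed in $O(nd\cdot q^{C_0k})$ time, after which Algorithm~\ref{alg:query} runs in time
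\[
O\big(nd/2^k+d\cdot q^{C_0k}+n\cdot2^{C_0k}q^3\big).
\]
\end{lemma}

\begin{proof}
We have $r\le N=q^{O(k)}$, $|\F^m|=q^{O(k)}$ and $|\cC|\le|J|=2^{O(k)}$. So each of the following takes $q^{O(k)}$ time by direct computation:
\begin{itemize}
\item constructing $\F$ with its addition and multiplication tables, the code $\cC$, the maps $s_c$ and the polynomials $Q_c$;
\item building the table of one block from Eq.~\eqref{eq:table};
\item computing all $N$ addresses of one piece of $\bv$ from Eq.~\eqref{eq:address}.
\end{itemize}
Choose $C_0$ so that these costs and the table size are at most $q^{C_0k}$, and so that $|J|\le2^{C_0k}$. Then $r\le n$ and $|J|\le d$, so padding at most doubles each dimension, and there are at most $4nd/(r|J|)$ blocks. This gives the preprocessing bound.

Line~\ref{line:address} takes $O(d\cdot q^{C_0k})$ time. We store each address as an offset into a table, which fits in a word. A lookup and a field addition then take constant time. By Lemma~\ref{lem:size}, all executions of Line~\ref{line:lookup} together take time
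\[
O\Big(\frac{nd}{r|J|}\cdot N\Big)=O(nd/2^k).
\]

Line~\ref{line:dft} is a Fourier transform on $\Z_L^{2hk}$. Transforming one coordinate at a time takes $O(kLN)=O(q^3N)$ time, and $N\le r|J|$. Line~\ref{line:out} takes $O(r|\cC|)$ time. Over the $O(n/r)$ row blocks, these two lines cost $O(n|J|q^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:omv}]
We may assume that $d$ exceeds any constant depending on $C$ and $\delta$, since otherwise the naive algorithm suffices. The entries of $\bM\bv$ have absolute value at most $d^{2C+1}$. They are therefore determined by their residues modulo the first $O(\log d)$ primes, all of which are at most $\log^2d$. Reducing $\bv$ and reconstructing $\bM\bv$ take $\wt O(n)$ time.

For each of these primes $p$ we apply Lemma~\ref{lem:time}, with a value $k\le\log d$ chosen below and with the least power $q$ of $p$ that satisfies Eq.~\eqref{eq:q}. Then $q\le p\cdot\max\{2^{128},2k\}\le\log^4d$. Set $\gamma=1/(16C_0)$.

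\vspace{2mm}
{\bf Square case.} Take $k=\lfloor\delta\log n/(8C_0\log\log n)\rfloor$. Then $2^{C_0k}\le q^{C_0k}\le n^{\delta/2}$, so the lemma applies. Summed over the primes, preprocessing takes $\wt O(n^{2+\delta/2})$ time, and a query takes time
\[
\wt O\big(n^2/2^k+n^{1+\delta/2}\big)=O\big(n^{2-\gamma\delta/\log\log n}\big).
\]

{\bf Tall case.} Take $k=\lfloor\log d/(2C_0)\rfloor$. Then $2^{C_0k}\le\sqrt d$ and $q^{C_0k}\le d^{2\log\log d}\le n^{\delta/2}$, so the lemma applies. Preprocessing takes $\wt O(n^{1+\delta/2}d)=O(n^{1+\delta})$ time, and a query takes time
\[
\wt O\big(nd^{1-1/(2C_0)}+dn^{\delta/2}+n\sqrt d\big)=O(nd^{1-\gamma}). \qedhere
\]
\end{proof}

\section{Fully dynamic LSR}\label{sec:lsr}

\begin{theorem}[Formal version of Theorem~\ref{thm:lsr-inf}]\label{thm:lsr}
There is an absolute constant $\gamma'>0$ such that, for every fixed $C\ge2$, the $C$-bounded fully dynamic LSR problem has a deterministic data structure with $\poly(d)$ preprocessing time and $O(d^{\,2-\gamma'/\log\log d})$ worst-case update time.
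\end{theorem}

\subsection{Data structure}

Let $\bG^{(t)}=(\bA^{(t)})^\top\bA^{(t)}$ and $\bg^{(t)}=(\bA^{(t)})^\top\bb^{(t)}$. The optimal solution is $\bx_\star^{(t)}=(\bG^{(t)})^{-1}\bg^{(t)}$. We maintain $\bg^{(t)}$ exactly, in $O(d)$ time per update.

By Definition~\ref{def:lsr}, there is a number $\kappa=d^{O(1)}\ge1$ that bounds $\|\bG^{(t)}\|$, $\|(\bG^{(t)})^{-1}\|$ and $\|\bg^{(t)}\|_2$ at all times. We choose it so that it also bounds $\|\bW\|^2$ for every matrix $\bW$ whose columns are at most $d$ data rows. Set
\[
\xi=\frac{d^{-2C}}{8\kappa^6},\qquad B=\lceil\sqrt d\,\rceil,
\]
and assume that $d$ is large enough that $3B\le d$.

Algorithm~\ref{alg:copy} describes one \emph{copy} of the data structure, attached to a reference time $t_0$. A copy absorbs, in order, at most $3B$ updates following $t_0$.

\begin{algorithm}[!htbp]
\caption{One copy, with reference time $t_0$}\label{alg:copy}
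\begin{algorithmic}[1]
\Statex \textsc{Build}
\State Compute $\bG^{(t_0)}$ exactly
\State Compute $\bH$ with $\|\bH-(\bG^{(t_0)})^{-1}\|\le\xi$ \Comment{Fact~\ref{fact:newton}}
\State Preprocess $\bH$ \Comment{Theorem~\ref{thm:omv}(1) with $\delta=0.4$}
\State Let $\bW,\bD,\bZ,\bK$ be empty matrices
\Statex \textsc{Absorb}($\ba$)
\State Append $\ba$ to $\bW$ and $\bH\ba$ to $\bZ$ as new columns \Comment{One OMv query}
\State Extend the diagonal matrix $\bD$ by $+1$ for an insertion or $-1$ for a deletion
\State Compute the new row and column of $\bK=\bD+\bW^\top\bZ$
\Statex \textsc{Solve}
\State $\by\gets\bH\bg^{(t)}$ \Comment{One OMv query}
\State Compute $\bX$ with $\|\bX-\bK^{-1}\|\le\xi$ \Comment{Fact~\ref{fact:newton}}
\State \Return $\bx=\by-\bZ\bX\bW^\top\by$
\end{algorithmic}
\end{algorithm}

All numbers have $O(\log d)$ bits, and we scale them by powers of two to apply Theorem~\ref{thm:omv}. Apart from the two approximate inversions, all arithmetic is exact. In particular, errors do not accumulate across updates.

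\subsection{Error analysis}

\begin{lemma}[Correctness]\label{lem:correct}
Suppose a copy has absorbed the updates $t_0+1,\dots,t$. Then $\bK$ is invertible with $\|\bK\|,\|\bK^{-1}\|\le d^{O(1)}$, and \textsc{Solve} returns a $d^{-C}$-approximate solution for time $t$.
\end{lemma}

\begin{proof}
We omit the superscript $(t)$. We have $\bG=\bG^{(t_0)}+\bW\bD\bW^\top$ and $\|\bH\|\le2\kappa$. Apply Fact~\ref{fact:perturb} with $\bN=(\bG^{(t_0)})^{-1}$. It shows that $\bH$ is invertible and that $\|\bH^{-1}-\bG^{(t_0)}\|\le2\kappa^2\xi$.

Hence $\wt\bG=\bH^{-1}+\bW\bD\bW^\top$ satisfies $\|\wt\bG-\bG\|\le2\kappa^2\xi\le1/(2\kappa)$. A second application of Fact~\ref{fact:perturb} gives
\[
\|\wt\bG^{-1}\|\le2\kappa
\qquad\text{and}\qquad
\|\wt\bG^{-1}-\bG^{-1}\|\le4\kappa^4\xi .
\]
By Fact~\ref{fact:woodbury}, $\bK$ is invertible, both $\|\bK\|$ and $\|\bK^{-1}\|$ are at most $1+2\kappa^2$, and $\wt\bG^{-1}\bg=\by-\bZ\bK^{-1}\bW^\top\by$. Therefore
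\begin{align*}
\|\bx-\bx_\star\|_2
&\le\|\bZ(\bX-\bK^{-1})\bW^\top\by\|_2+\|(\wt\bG^{-1}-\bG^{-1})\bg\|_2\\
&\le\xi\,\|\bH\|^2\|\bW\|^2\|\bg\|_2+4\kappa^5\xi
\ \le\ 8\kappa^5\xi .
\end{align*}
Since $\|\bA\|\le\kappa$, we get $\|\bA(\bx-\bx_\star)\|_2\le8\kappa^6\xi=d^{-2C}$.

The optimal residual is the product of $[\bA,\bb]$ with $(\bx_\star,-1)$, a vector of norm at least $1$. So $\|\bA\bx_\star-\bb\|_2\ge d^{-C}$, and the triangle inequality gives Eq.~\eqref{eq:lsr} with $\eps=d^{-C}$.
\end{proof}

\subsection{Runtime analysis}

\begin{proof}[Proof of Theorem~\ref{thm:lsr}]
Let $\gamma'=0.4\gamma$, and let $\mathcal T=O(d^{\,2-\gamma'/\log\log d})$ be the time of one OMv query. The copy with $t_0=0$ is built during preprocessing and answers the first $3B$ updates. At every positive multiple $t_0$ of $B$ we start a new copy, which goes through three phases of $B$ updates each.
\begin{enumerate}
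\item It runs \textsc{Build}, spreading the work evenly over the phase.
\item It absorbs two recorded updates per step, and so is current at time $t_0+2B$.
\item It absorbs each new update and calls \textsc{Solve}. At the end of this phase it is discarded.
\end{enumerate}
At most three copies exist at any time, and every update is answered by a copy that is current. Correctness follows from Lemma~\ref{lem:correct}.

By time $t_0$ the previous copy has computed $\bG^{(t_0-B)}$. So $\bG^{(t_0)}$ is obtained by adding one product of a $d\times B$ and a $B\times d$ matrix. Thus \textsc{Build} takes $\wt O(d^{2.4})$ time, which is $\wt O(d^{1.9})$ per update. \textsc{Absorb} takes $\mathcal T+O(dB)$ time. \textsc{Solve} takes $\mathcal T+\wt O(B^{2.4}+dB)$ time, when its last line is evaluated from right to left. The worst-case update time is therefore $O(\mathcal T)+\wt O(d^{1.9})=O(d^{\,2-\gamma'/\log\log d})$.
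\end{proof}

\begin{remark}[Faster integer OMv is necessary]\label{rem:converse}
A variant of the reductions in \cite{JPW23} gives a converse. Given $\bM\in\Z^{n\times n}$ with $O(\log n)$-bit entries, start from the rows of
\[
\bA_0=\begin{bmatrix}\bI&0\\-\bM&\bI\end{bmatrix}
\]
with labels $0$, together with one zero row with label $1$. To answer an integer query $\bv$, insert the row $\ba=(\bv,\mathbf 0)$ with label $1+\|\bv\|_2^2$, read the solution, and delete the row.

Since $(\bA_0^\top\bA_0)^{-1}\ba=(\bv,\bM\bv)$, Fact~\ref{fact:woodbury} shows that the optimum after the insertion is $\bx_\star=(\bv,\bM\bv)$. An $\eps$-approximate solution satisfies $\|\bA(\bx-\bx_\star)\|_2^2\le3\eps\|\bb\|_2^2$. For a large enough constant $C$ the instance is $C$-bounded, and rounding the output recovers $\bM\bv$. So any further improvement of Theorem~\ref{thm:lsr} would also improve the query time in Theorem~\ref{thm:omv}(1), with polynomial preprocessing.
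\end{remark}

\appendix
\section{Missing proof from Section 3}\label{app:newton}

\begin{proof}[Proof of Fact~\ref{fact:newton}]
We use Newton's iteration. Let $\Lambda=d^{O(1)}$ be a power of two with $\Lambda\ge\max\{2,\|\bN\|,\|\bN^{-1}\|\}$, and let $\eta=\min\{\Lambda^{-4}/10,\ \xi/(3\Lambda)\}$. Start from $\bX=\Lambda^{-2}\bN^\top$. The residual $\bE=\bI-\bN\bX$ then satisfies $\|\bE\|\le1-\Lambda^{-4}$.

In each step, replace $\bX$ by $\bX(2\bI-\bN\bX)$ and round its entries. Without rounding, the new residual would be $\bE^2$. With $O(\log d)$ bits of precision, rounding changes it by at most $\eta$ in norm.

If $\|\bE\|\le1-x$ with $\Lambda^{-4}\le x\le1/2$, then the new residual has norm at most $1-1.5x+\eta\le1-1.4x$. So $\|\bE\|\le1/2$ after $O(\log d)$ steps. From then on each step gives a residual of norm at most $\|\bE\|/2+\eta$, and after $O(\log d)$ more steps $\|\bE\|\le3\eta$. At that point
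\[
\|\bX-\bN^{-1}\|\le\|\bN^{-1}\|\,\|\bE\|\le\xi .
\]
Throughout, $\|\bX\|=\|\bN^{-1}(\bI-\bE)\|\le2\Lambda$, so all entries have $O(\log d)$ bits. Each step uses two matrix products, and the total time is $\wt O(n^{2.4})$.
\end{proof}

\end{document}
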